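\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newcommand{\C}{\mathbb C}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Top}{Top}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{question}{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\title{Residual finiteness of extra-large type Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an elementary proof that Artin groups with all labels $\geq 4$ are residually finite. For three generators this recovers a theorem of Jankiewicz, with no exceptional triples. The proof uses a noncommutative version of the Burau representation to embed the Artin group in a matrix group over the group ring of a free product of cyclic groups.
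\end{abstract}

\maketitle

Recall that a group is \emph{residually finite} when each of its nontrivial elements survives in some finite quotient. Consider a finite simple graph $\Gamma$ with vertex set $S$, in which each edge $\{s,t\}$ carries an integer label $M_{st}\geq 2$, and put $M_{st}=\infty$ for non-adjacent vertices. The \emph{Artin group} of $\Gamma$ is
\[
\Art_\Gamma=\langle S\mid (s,t)_{M_{st}}=(t,s)_{M_{st}}\text{ whenever }M_{st}<\infty\rangle,
\]
where $(s,t)_M=sts\cdots$ has $M$ letters. With two or three generators we write $\Art_M$ or $\Art_{MNP}$, listing the labels. Following Appel--Schupp \cite{AS83}, $\Art_\Gamma$ has \emph{extra-large type} if all labels are at least $4$.

The main theorem of Jankiewicz's paper \cite{Jan20} states that $\Art_{MNP}$ is residually finite if $M,N,P\geq 4$ and $(M,N,P)$ is not a permutation of $(2m+1,4,4)$. Our purpose is to give a short proof of it. The argument needs neither the exception nor the restriction to three generators.

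\begin{thmx}\label{thm:A}
Every Artin group of extra-large type is residually finite. In particular, $\Art_{MNP}$ is residually finite whenever $4\leq M,N,P\leq\infty$.
\end{thmx}

To our knowledge, Theorem~\ref{thm:A} is new in this generality. We deduce it from an embedding theorem. Throughout, $\Lambda=\C[q^{\pm1}]$.

\begin{thmx}\label{thm:B}
An Artin group of extra-large type with $n$ generators embeds in $\GL_{n+1}(\Lambda[H])$, where $H$ is a free product of finitely many cyclic groups.
\end{thmx}

Theorem~\ref{thm:B} is proved directly from the presentation. To pass to Theorem~\ref{thm:A} we quote two classical facts: free products of residually finite groups are residually finite \cite{Gru57}, and so are finitely generated linear groups over a field \cite{Mal40}.

We know of two earlier proofs for three generators. Both begin by splitting $\Art_{MNP}$ as an amalgam of free groups, and then study the intersections of conjugates of the edge group. The proof in \cite{Jan20} goes on to construct a hyperbolic virtually special quotient of an index two subgroup, using theorems of Bestvina--Feighn, Hsu--Wise and Haglund--Wise, and concludes with Wise's theorem on algebraically clean graphs of groups. The later proof in \cite{Jan23} shows that the splitting has finite stature and applies the separability theorem of Huang--Wise \cite{HW19}. Here all of this is replaced by a computation with $2\times2$ matrices and an induction on length. On the other hand, we do not recover the splitting itself, and the splitting methods reach many triples containing a label $2$ or $3$ \cite{Jan21,Jan23,Mey24}, where ours does not apply.

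With more generators, residual finiteness is known for spherical Artin groups, which are linear \cite{CW02,Dig03}, for even Artin groups of FC type \cite{BMP19}, and for the families in \cite{BJP18} and \cite[Section~6]{Jan20}. Goldman \cite{Gol24} proved it when $\Gamma$ has no triangle and no $4$-cycle with all labels $2$.

Our representation is modelled on Squier's extension of the Burau representation to Artin groups \cite{Squ88}, in which a pair $s,t$ contributes the number $2\cos(\pi/M_{st})$. The Artin relation only requires this number to be a root of a Chebyshev polynomial. We replace it by a formal root $\theta_{st}$, and let the roots attached to different pairs generate a free product. Lengths in that free product then measure a word length in the Artin group, and this gives faithfulness.

Coefficients of this kind have been used before. Reflection representations with noncommutative Cartan matrices go back to Dyer, see Pilkington \cite{Pil21}, and Heng--Paris \cite{HP25} study them over fusion rings. Dimitrov--Paquette--Wehlau--Xu \cite{DPWX21} relate path algebras with Chebyshev relations to group algebras of free products of cyclic groups. For two generators, faithfulness of the Burau representation is due to Squier, see also Lehrer--Xi \cite{LX01}. Proposition~\ref{prop:dihedral} is a refinement in that spirit, proved by the familiar method of following leading terms along a normal form. Since our coefficient ring is noncommutative, Theorem~\ref{thm:B} does not answer the following.

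\begin{question}
Is every Artin group of extra-large type linear over a field?
\end{question}

Section~\ref{sec:rings} sets up notation for group rings and reduces Theorem~\ref{thm:A} to Theorem~\ref{thm:B}. The representation is constructed in Section~\ref{sec:burau}. Section~\ref{sec:dihedral} contains the computation for two generators, and Section~\ref{sec:faithful} contains the induction which proves both theorems.

\section{Group rings of free products}\label{sec:rings}

In this section $H$ is the free product of finitely many cyclic groups $H_e$, and $R=\Lambda[H]$.

\subsection{Basic definitions}
The \emph{length} of $v\in H$ is the number of syllables in its free product normal form. We say that $v$ \emph{starts in $e$} if its first syllable lies in $H_e$. The identity has length $0$ and starts nowhere. A \emph{term} of $f\in R$ is an element of $H$ whose coefficient in $f$ is nonzero. Since normal forms are unique and $\Lambda$ is a domain, we have the following.

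\begin{obs}\label{obs:terms}
Let $c\in\Lambda[H_e]$, and suppose that all terms of $f\in R$ have length $\leq d$. Then all terms of $cf$ have length $\leq d+1$. Those of length $d+1$ are exactly the products $uv$, where $u\neq1$ is a term of $c$, and $v$ is a term of $f$ of length $d$ which does not start in $e$.
\end{obs}

\subsection{Residual finiteness}
\begin{lem}\label{lem:rf}
Every finitely generated subgroup $G<\GL_n(R)$ is residually finite.
\end{lem}

\begin{proof}
Let $g\in G$ be nontrivial, and let $f$ be a nonzero entry of $g-I$. By \cite{Gru57}, $H$ has a finite quotient $\bar H$ in which the terms of $f$ remain distinct. Then $g$ has nontrivial image in $\GL_n(\Lambda[\bar H])$, which embeds in $\GL_{n|\bar H|}(\C(q))$. The image of $G$ is residually finite by \cite{Mal40}.
\end{proof}

\section{Artin groups and their Burau representations}\label{sec:burau}

From now on all labels lie in $\{4,5,\dots,\infty\}$. We construct the representation for two generators first, and then in general.

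\subsection{The representation of a $2$-generator Artin group}\label{sec:two}
Define polynomials $[i]\in\C[\theta]$ by $[0]=0$, $[1]=1$ and $[i+1]=\theta[i]-[i-1]$. The value of $[i]$ at $\theta=2\cos\varphi$ is $\sin(i\varphi)/\sin\varphi$. Put
\[
\Lambda_M=\Lambda[\theta]/([M])\quad\text{for }M<\infty,\qquad \Lambda_\infty=\Lambda[\theta].
\]
An element of $\Lambda_M$ is \emph{constant} if it lies in $\Lambda$. For finite $M$, the polynomial $[M]$ has the simple roots $\vartheta_j=2\cos(j\pi/M)$, $1\leq j\leq M-1$, so $\Lambda_M$ is the ring of $\Lambda$-valued functions on these roots. At each root $[M+1]=-[M-1]=\pm1$ and $[M-2]=\theta[M-1]$.

Let $s,t$ be the generators of $\Art_M$. We index $2\times2$ matrices by $s,t$, in this order, and denote the matrix units by $E_{ab}$. Put
\[
\delta=q+q^{-1},\qquad K=\begin{pmatrix}-\delta&\theta\\ \theta&-\delta\end{pmatrix},\qquad D=\det K=q^2+2-\theta^2+q^{-2},\qquad J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
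\]
For $a\in\{s,t\}$ the matrices $\rho(a^{\pm1})=I+q^{\pm1}E_{aa}K$ are mutually inverse, and $\rho(t)=J\rho(s)J$. By induction on $i\geq1$,
\begin{equation}\label{eq:power}
(\rho(s)J)^i=\begin{pmatrix}q\theta&-q^2\\1&0\end{pmatrix}^{i}=q^i\begin{pmatrix}[i+1]&-q[i]\\ q^{-1}[i]&-[i-1]\end{pmatrix}.
\end{equation}
For $i=M<\infty$ this is the scalar $q^M[M+1]$. Hence $(\rho(s)J)^M=(J\rho(s))^M=(\rho(t)J)^M$, and cancelling $J^M$ gives the Artin relation. We obtain a homomorphism $\rho:\Art_M\to\GL_2(\Lambda_M)$.

For $g\in\Art_M$ there is a unique matrix $c(g)=(c_{ab}(g))$ over $\Lambda_M$ such that
\[
\rho(g)=I+c(g)K.
\]
It is unique because $D$ is monic in $q$, and so is not a zero divisor. It exists because it can be computed from $c(a^{\pm1})=q^{\pm1}E_{aa}$ by the rule
\begin{equation}\label{eq:product}
c(gh)=c(g)+c(h)+c(g)Kc(h).
\end{equation}
For example, $c(a^k)=\gamma_kE_{aa}$, where $\gamma_k=(1-(-q^2)^k)/\delta\in\Lambda$ is nonzero for $k\neq0$.

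\subsection{The representation of a general Artin group}\label{sec:general}
Let $S^+=S\sqcup\{o\}$, and put $M_{os}=\infty$ for $s\in S$. For each two-element subset $e=\{s,t\}$ of $S^+$, let $H_e$ be a cyclic group of order $M_{st}-1$. Fix an embedding of $\Lambda$-algebras
\[
\Lambda_{M_{st}}\hookrightarrow\Lambda[H_e],\qquad\theta\mapsto\theta_{st}=\theta_{ts}.
\]
For finite $M_{st}$ this is possible because both algebras are isomorphic to $\Lambda^{M_{st}-1}$. For $M_{st}=\infty$ send $\theta$ to a generator of $H_e\cong\mathbb Z$. A nonconstant element, such as $\theta$, then has a term different from $1$.

Let $H$ be the free product of all the $H_e$, and let $R=\Lambda[H]$. On the right $R$-module of column vectors $\xi=(\xi_p)_{p\in S^+}$, with standard basis $(\alpha_p)$, define for $s\in S^+$
\[
\lambda_s(\xi)=-\delta\xi_s+\sum_{p\neq s}\theta_{sp}\xi_p,\qquad s^{\pm1}\cdot\xi=\xi+q^{\pm1}\alpha_s\lambda_s(\xi).
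\]

\begin{lem}\label{lem:action}
These formulas define a homomorphism $\Art_\Gamma\to\GL_{|S|+1}(R)$. A word in $s^{\pm1},t^{\pm1}$ which represents $g\in\Art_{M_{st}}$ acts by
\begin{equation}\label{eq:action}
\xi\mapsto\xi+\sum_{a,b\in\{s,t\}}\alpha_a\,c_{ab}(g)\,\lambda_b(\xi).
\end{equation}
\end{lem}

\begin{proof}
Since $\lambda_a(\alpha_b)=K_{ab}$ for $a,b\in\{s,t\}$, maps of the form \eqref{eq:action} compose by the rule \eqref{eq:product}. So \eqref{eq:action} holds by induction on the length of the word. It depends only on $g$, so $s^{\pm1}$ act by inverse maps and the Artin relations hold.
\end{proof}

\section{Matrix coefficients of $2$-generator Artin groups}\label{sec:dihedral}

\subsection{The statement}
The goal of this section is to show that the entries of $c(g)$ are constant only for the evident reasons.

\begin{prop}\label{prop:dihedral}
Let $4\leq M\leq\infty$ and $g\in\Art_M$.
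\begin{enumerate}
\item If $c_{ts}(g)$ is constant, then $g\in\gen s\gen t$.
\item If $c_{ss}(g)$ is constant, then $g\in\gen t\gen s\gen t$.
\end{enumerate}
By symmetry, the same holds with $s$ and $t$ exchanged.
\end{prop}

The next two subsections prepare the proof for finite $M$.

\subsection{A normal form}
Let $\hat A=\Art_M\rtimes\gen\tau$, where the involution $\tau$ exchanges $s$ and $t$, and extend $\rho$ by $\rho(\tau)=J$. By the Artin relation, $z=(s\tau)^M$ equals $(\tau s)^M$. Thus $z$ commutes with $\tau$ and with $s\tau$, so it is central. For $i\in\mathbb Z$ put $w_i=(s\tau)^i\tau$. Then
\[
w_1=s,\qquad w_0=\tau,\qquad w_{-1}=t^{-1},\qquad w_{i+M}=zw_i,\qquad w_iw_0w_j=w_{i+j}.
\]
In particular, $w_{M-1}=zt^{-1}$ and $w_{M-2}=zt^{-1}\tau t^{-1}$.

\begin{lem}\label{lem:normal}
Every $g\in\hat A$ can be written as $z^kt^lw_{i_1}\cdots w_{i_r}t^{l'}$, where $r\geq0$, $1\leq i_j\leq M-1$, and $i_1,i_r\neq M-1$.
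\end{lem}

\begin{proof}
The elements $s,\tau,t^{-1}$ generate $\hat A$ as a monoid, so there is such an expression with arbitrary integers $i_j$. Choose one with $r$ minimal. By changing $k$ we can assume $0\leq i_j\leq M-1$. Minimality gives $i_1,i_r\neq M-1$. If $r\geq2$, it also gives $i_j\neq0$ for all $j$, since $w_iw_0w_j=w_{i+j}$, $w_0w_j=tw_{j-1}$ and $w_jw_0=w_{j-1}t$. If $r=1$ and $i_1=0$, replace $w_0$ by $z^{-1}tw_{M-2}t$.
\end{proof}

\subsection{Leading terms}
Let $\omega=(\delta,\theta)^{\mathsf T}$, so that $K\omega=(-D,0)^{\mathsf T}$. For $g\in\hat A$, let $F(g)$ be the first coordinate of $\rho(g)\omega$. The matrix $\rho(t)$ fixes $\omega$ and preserves first coordinates. Hence
\begin{equation}\label{eq:invariance}
F(z^kt^lgt^{l'})=(q^M[M+1])^kF(g).
\end{equation}
For $g\in\Art_M$ we have $\rho(g)\omega=\omega+c(g)K\omega$, that is,
\begin{equation}\label{eq:F}
F(g)=\delta-Dc_{ss}(g),\qquad F(\tau g)=\theta-Dc_{ts}(g).
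\end{equation}
Below, dots stand for lower powers of $q$.

\begin{lem}\label{lem:leading}
Let $g$ be written as in Lemma~\ref{lem:normal}, with $r\geq1$, and let $\Pi=[i_1]\cdots[i_r]$. There is an integer $n$ such that $F(g)=\pm\Pi q^n+\cdots$ at every root of $[M]$. At the roots where $\Pi\neq0$,
\[
F(g)=\pm\Pi q^n(1-\kappa q^{-2}+\cdots),\qquad\text{where}\quad\kappa=\frac{[i_r+2]}{[i_r]}+\sum_{j=1}^{r-1}\frac{[i_j+1][i_{j+1}-1]}{[i_j][i_{j+1}]}.
\]
At $\vartheta_1$ we have $\Pi>0$, and every summand of $\kappa$ is nonnegative.
\end{lem}

\begin{proof}
By \eqref{eq:invariance} we can assume $g=w_{i_1}\cdots w_{i_r}$. By \eqref{eq:power},
\[
\rho(w_i)=-q^{i+1}\begin{pmatrix}[i]&-q^{-1}[i+1]\\ q^{-1}[i-1]&-q^{-2}[i]\end{pmatrix},\qquad\omega=q\begin{pmatrix}1+q^{-2}\\ \theta q^{-1}\end{pmatrix}.
\]
This gives the first claim. If $[i]\neq0$, then $\rho(w_i)$ takes a vector $(1-\kappa q^{-2}+\cdots,\ \eta q^{-1}+\cdots)^{\mathsf T}$ to $-q^{i+1}[i]$ times a vector of the same form, with
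\[
\kappa'=\kappa+\eta\frac{[i+1]}{[i]},\qquad\eta'=\frac{[i-1]}{[i]}.
\]
Start from $(\kappa,\eta)=(-1,\theta)$ and apply $w_{i_r},\dots,w_{i_1}$ in turn. As $\theta[i_r+1]-[i_r]=[i_r+2]$, we get the formula for $\kappa$. Finally, at $\vartheta_1$ we have $[i]>0$ for $0<i<M$ and $[0]=[M]=0$, and all the indices in the formula lie between $0$ and $M$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:dihedral}}

\begin{proof}[Proof for $M<\infty$]
(1) By \eqref{eq:product} and induction, the diagonal entries of $c(g)$ are even in $\theta$ and the other entries are odd. Both $\pm\vartheta_1$ are roots, so the constant $c_{ts}(g)$ is zero. By \eqref{eq:F}, $F(\tau g)=\theta$.

Write $\tau g$ as in Lemma~\ref{lem:normal}, and evaluate at $\vartheta_1$. Since $F(1)=\delta$ is not a monomial in $q$, we have $r\geq1$. By Lemma~\ref{lem:leading}, every summand of $\kappa$ vanishes. So $i_r=M-2$, and for each $j<r$ either $i_j=M-1$ or $i_{j+1}=1$. If $r\geq2$, then $i_1\neq M-1$ successively forces $i_2=\dots=i_r=1$, whereas $M-2\geq2$. Thus $r=1$ and $i_1=M-2$, which means that $\tau g\in z^k\gen t\tau\gen t$ for some $k$. As $F(\tau)=\theta=F(\tau g)$, equation \eqref{eq:invariance} gives $k=0$. Hence $g\in\gen s\gen t$.

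(2) Let $x=c_{ss}(g)\in\Lambda$, so that $F(g)=\delta-Dx$. The automorphism of $\Art_M$ inverting $s$ and $t$ preserves $\gen t\gen s\gen t$, and it replaces $q$ by $q^{-1}$ in $c(g)$. We can therefore assume that either $x=0$, or $x=\mu q^d+\cdots$ with $\mu\neq0$ and $d\geq0$. Write $g$ as in Lemma~\ref{lem:normal}.

We claim that all the $i_j$ equal $1$. Suppose $r\geq1$. Then $x\neq0$, since $F(g)=\delta$ would give $\kappa=-1$ at $\vartheta_1$. So at every root $F(g)$ has leading term $-\mu q^{d+2}$, and its coefficient of $q^d$ is $\mu\theta^2$ plus a number independent of the root. Comparison with Lemma~\ref{lem:leading} at $\vartheta_1$ gives $n=d+2$, and then $|\Pi|=|\mu|$ at every root. But the ratio
\[
\frac{[i](\vartheta_2)}{[i](\vartheta_1)}=\frac{\cos(i\pi/M)}{\cos(\pi/M)}
\]
has modulus $1$ for $i\in\{1,M-1\}$, and modulus less than $1$ for $1<i<M-1$. Hence every $i_j$ is $1$ or $M-1$, and $i_1=i_r=1$. The formula for $\kappa$ now reads
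\[
\kappa=\theta^2-1+\nu\theta^2
\]
at every root, where $\nu$ counts the indices $j$ with $(i_j,i_{j+1})=(1,M-1)$. The coefficient of $q^d$ in $F(g)$ is $\mu\kappa$, so $\kappa-\theta^2$ is independent of the root. Since $M\geq4$, we have $\vartheta_1^2\neq\vartheta_2^2$. Thus $\nu=0$, which proves the claim.

So $g=z^kt^ls^rt^{l'}$ with $r\geq0$, and $F(g)=\zeta F(s^r)$ where $\zeta=(q^M[M+1])^k$. The leading terms of $F(g)=\delta-Dx$ and $F(s^r)=\delta-D\gamma_r$ are independent of the root, so $\zeta$ is constant. In the equation
\[
(\zeta-1)\delta=D(\zeta\gamma_r-x)
\]
everything is constant except $D$, which takes different values at $\vartheta_1$ and $\vartheta_2$. Hence both sides vanish, $\zeta=1$, and $k=0$.
\end{proof}

\begin{proof}[Proof for $M=\infty$]
Let $g_1\cdots g_r$ be an alternating product of nontrivial powers of $s$ and $t$, with $g_1\in\gen a$ and $g_r\in\gen b$. Expanding by \eqref{eq:product}, we see that $c_{ab}(g_1\cdots g_r)$ has degree exactly $r-1$ in $\theta$, since only the summand $c(g_1)K\cdots Kc(g_r)$ contributes to that degree. Also by \eqref{eq:product}, $c_{ts}(g)$ depends only on the double coset $\gen sg\gen t$, and $c_{ss}(g)$ only on $\gen tg\gen t$. If $g\notin\gen s\gen t$, the first double coset contains an alternating product with $(a,b)=(t,s)$ and $r\geq2$. If $g\notin\gen t\gen s\gen t$, the second contains one with $(a,b)=(s,s)$ and $r\geq3$.
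\end{proof}

\begin{remark}
In $\Lambda_3$ we would have $\theta^2=1$, so $c_{ss}(g)$ would always be constant. This is why the label $3$ is excluded.
\end{remark}

\section{Residual finiteness of extra-large type Artin groups}\label{sec:faithful}

We return to the action of Section~\ref{sec:general}, and write $\xi^g=g\cdot\alpha_o$ for $g\in\Art_\Gamma$. We will show that the longest terms of $\xi^g$ record a word length of $g$.

\subsection{Weight and heads}
\begin{defn}
The \emph{weight} $\|g\|$ is the minimum of $|T_1|+\dots+|T_r|$ over all factorizations $g=g_1\cdots g_r$, where $g_i\in\gen{T_i}$ and each $T_i\subseteq S$ has one or two elements. A set $T\subseteq S$ with one or two elements is a \emph{head} of $g$ if
\begin{equation}\label{eq:head}
g=g'h\qquad\text{with}\qquad g'\in\gen T,\quad\|g\|=|T|+\|h\|.
\end{equation}
We say that $g$ \emph{absorbs} $s\in S$ if $s$ belongs to some head of $g$.
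\end{defn}

The identity has weight $0$ and no head, and every other element has a head. Merging two adjacent factors gives the following.

\begin{obs}\label{obs:merge}
If $h$ absorbs $s$, then $\|s^kh\|\leq\|h\|$ for all $k$. In \eqref{eq:head}, no head of $h$ contains $T$ or is contained in $T$.
\end{obs}

In the situation of \eqref{eq:head}, Lemma~\ref{lem:action} shows that $\xi^g$ and $\xi^h$ have the same coordinates outside $T$, and that
\begin{align}
\xi^g_s&=\xi^h_s+\gamma_k\lambda_s(\xi^h)&&\text{if }T=\{s\}\text{ and }g'=s^k,\label{eq:one}\\
\xi^g_s&=\xi^h_s+c_{ss}(g')\lambda_s(\xi^h)+c_{st}(g')\lambda_t(\xi^h)&&\text{if }T=\{s,t\}.\label{eq:two}
\end{align}
In \eqref{eq:one} we have $k\neq0$, so $\gamma_k\neq0$. In \eqref{eq:two}, $c(g')$ is computed from any preimage of $g'$ in $\Art_{M_{st}}$.

\subsection{Top terms}
Applying Observation~\ref{obs:terms} to each summand of $\lambda_s$ gives the following.

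\begin{obs}\label{obs:lambda}
Suppose that all terms of the coordinates of $\xi$ have length $\leq d$. Then all terms of $\lambda_s(\xi)$ have length $\leq d+1$, and those of length $d+1$ start in pairs containing $s$. One of them starts in $\{s,p\}$ if and only if $\xi_p$ has a term of length $d$ which does not start in $\{s,p\}$.
\end{obs}

By \eqref{eq:one}, \eqref{eq:two} and induction, all terms of the coordinates of $\xi^g$ have length $\leq\|g\|$. Call those of length $\|g\|$ \emph{top terms}, and let $\Top(g)$ be the set of $p\in S^+$ such that $\xi^g_p$ has a top term. For example, $\Top(1)=\{o\}$. The same two formulas, with Observation~\ref{obs:terms}, also locate the top terms.

\begin{obs}\label{obs:top}
If $T$ is a head of $g$, then $\Top(g)\subseteq T$. If moreover $|T|=2$, then every top term of $\xi^g$ starts in $T$.
\end{obs}

It remains to show that top terms exist. For the induction we need a more precise statement.

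\begin{prop}\label{prop:top}
If $g\neq1$, then $\Top(g)$ is a head of $g$.
\end{prop}

\begin{lem}\label{lem:step}
Suppose that Proposition~\ref{prop:top} holds for elements of weight $\leq d$, and let $\|h\|=d$.
\begin{enumerate}
\item If $h$ absorbs two distinct generators $s,t$, then $\{s,t\}$ is a head of $h$.
\item If $h$ does not absorb $s\in S$, and $p\in\Top(h)$, then $p\neq s$ and $\lambda_s(\xi^h)$ has a term of length $d+1$ starting in $\{s,p\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By assumption $\xi^h$ has a top term. By Observation~\ref{obs:top}, $h$ has at most one head of size two, and a head of size one equals $\Top(h)$, so it lies in every other head. Hence the heads of $h$ are nested, and the largest one is $\{s,t\}$.

(2) We use induction on $d$. The set $\Top(h)$ is either $\{o\}$ or a head of $h$, so it does not contain $s$. By Observation~\ref{obs:lambda}, it suffices to find a top term of $\xi^h_p$ which does not start in $\{s,p\}$. If $h=1$, take the term $1$. If $|\Top(h)|=2$, then any top term will do, by Observation~\ref{obs:top}.

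Otherwise $h=p^kh'$ with $\|h'\|=d-1$, and $h'$ does not absorb $p$ by Observation~\ref{obs:merge}. If $\Top(h')$ were $\{s\}$, then $\{s\}$ would be a head of $h'$, and $\{p,s\}$ would be a head of $h$, although $h$ does not absorb $s$. So the nonempty set $\Top(h')$ contains some $p'\neq s$. By induction, $\lambda_p(\xi^{h'})$ has a term of length $d$ starting in $\{p,p'\}$. By \eqref{eq:one}, it is a term of $\xi^h_p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:top}]
We use induction on $\|g\|$. Choose a head $T$ of $g$ of the smallest size, write $g=g'h$ as in \eqref{eq:head}, and let $d=\|h\|$. By Observation~\ref{obs:top}, it suffices to show that every $s\in T$ lies in $\Top(g)$. The set $\Top(h)$ is either $\{o\}$ or a head of $h$, so by Observation~\ref{obs:merge} we can pick $p\in\Top(h)-T$.

If $T=\{s\}$, then $h$ does not absorb $s$, and $s\in\Top(g)$ by Lemma~\ref{lem:step}(2) and \eqref{eq:one}.

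Now let $T=\{s,t\}$. We claim that for some $b\in T$, the element $h$ does not absorb $b$ and $c_{sb}(g')$ is not constant. By the choice of $T$, the set $\{t\}$ is not a head of $g$. So $g$ cannot be written as $t^ih_1$ with $\|h_1\|\leq d+1$.
\begin{itemize}
\item If $h$ does not absorb $t$, take $b=t$. Were $c_{st}(g')$ constant, Proposition~\ref{prop:dihedral}(1) would give $g=t^i(s^jh)$, with $\|s^jh\|\leq d+1$.
\item If $h$ absorbs $t$, then it does not absorb $s$, by Lemma~\ref{lem:step}(1) and Observation~\ref{obs:merge}. Take $b=s$. Were $c_{ss}(g')$ constant, Proposition~\ref{prop:dihedral}(2) would give $g=t^i(s^jt^kh)$, with $\|s^jt^kh\|\leq d+1$.
\end{itemize}
This proves the claim.

By Lemma~\ref{lem:step}(2), $\lambda_b(\xi^h)$ has a term $v$ of length $d+1$ starting in $\{b,p\}\neq T$. Let $u\neq1$ be a term of $c_{sb}(g')$. By Observation~\ref{obs:terms}, $uv$ is a term of $c_{sb}(g')\lambda_b(\xi^h)$ of length $d+2$. We check that it does not cancel in \eqref{eq:two}. It is too long to be a term of $\xi^h_s$. Let $b'$ be the other element of $T$. Since $b'\notin\{b,p\}$, Observation~\ref{obs:lambda} shows that $v$ is not a term of $\lambda_{b'}(\xi^h)$, so $uv$ is not a term of $c_{sb'}(g')\lambda_{b'}(\xi^h)$. Thus $uv$ is a top term of $\xi^g_s$.
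\end{proof}

\subsection{Proof of the main theorems}
\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Let $g\in\Art_\Gamma$ be nontrivial. By Proposition~\ref{prop:top}, some coordinate of $g\cdot\alpha_o$ has a term of length $\|g\|\geq1$, so $g\cdot\alpha_o\neq\alpha_o$. Hence the homomorphism of Lemma~\ref{lem:action} is injective, which is Theorem~\ref{thm:B}. Theorem~\ref{thm:A} follows by Lemma~\ref{lem:rf}.
\end{proof}

\end{document}
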